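# Exact rates for testing regularity and shape in Gaussian white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carpentier showed that testing membership of a Besov ball $B^s_{2,\infty}$ is no harder than signal detection, and asked whether the complexity of a null hypothesis influences its separation rate. We determine the rate, including logarithms, for every $B^s_{p,\infty}$ ball with $2\le p\le\infty$ and for the hypothesis $\|f^{(s)}\|_\infty\le B$. There are three regimes, and $p=2$ is the only case in which the null never matters. Our methods also close two older gaps. We find the exact rate for testing positivity, monotonicity and convexity, which Juditsky and Nemirovski (2002) determined up to a power of $\log n$. We also find the exact rate for estimating a non-smooth $L_r$ norm over a Hölder ball, left open by Lepski, Nemirovski and Spokoiny (1999). It is faster than the rate that was expected to be optimal.

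## 1. Introduction

### 1.1 Setting

We observe $dY=f\,dx+n^{-1/2}dW$ on $[0,1]$. For a smoothness $s>0$ put
$$L=\log n,\qquad h=(L/n)^{1/(2s+1)},\qquad \psi=h^s .$$
Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on fixed parameters. Throughout, $n$ is large.

Let $(e_{ji})$ be a sufficiently regular Cohen–Daubechies–Vial wavelet basis [6], whose lowest level consists of scaling functions. Level $j$ has $d_j\asymp2^j$ elements, and $Q_j$ is the projection on it. Write $\theta_{ji}(f)=d_j^{1/2}\langle f,e_{ji}\rangle$. For $x=(x_1,\dots,x_d)$ let $|x|_p=(d^{-1}\sum|x_i|^p)^{1/p}$, so that $|\theta_j(f)|_2=\|Q_jf\|_2$. We use the following sets.

- The Besov ball $\Sigma_p(s,B)=\{f:|\theta_j(f)|_p\le B2^{-js}\text{ for all }j\}$.
- For integer $s$, the class $\mathrm{Lip}(s,B)=\{f:\|f^{(s)}\|_\infty\le B\}$.
- The Hölder ball $H(s,B)$. With $s=l+\beta$, $l$ an integer and $0<\beta\le1$, it is defined by $\|f\|_\infty\le B$ and $|f^{(l)}(x)-f^{(l)}(y)|\le B|x-y|^\beta$. It lies in $\Sigma_\infty(s,CB)$.
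- The cone $K_k=\{f:f^{(k)}\ge0\text{ as a distribution on }(0,1)\}$. The cases $k=0,1,2$ are positivity, monotonicity and convexity.

Fix $\alpha\in(0,1)$. The *separation rate* $\rho_n$ of a testing problem with separation parameter $\rho$ is the infimum of the $\rho$ for which some test, possibly randomized, has maximal type I plus maximal type II error at most $\alpha$.

### 1.2 Previous results

**Regularity.** For $0<t<s$ consider
$$H_0:f\in K\qquad\text{against}\qquad H_1:f\in\Sigma_2(t,B'),\quad \operatorname{dist}_{L_2}(f,K)\ge\rho. \tag{1}$$
For $K=\{0\}$ the rate is Ingster's $\eta_n=n^{-2t/(4t+1)}$ [12]. For $K=\Sigma_2(s,B)$, Bull and Nickl [2] obtained the upper bound $\eta_n+n^{-s/(2s+1)}$, whose second term reflects the entropy of the null. Carpentier [4] removed that term, and Gutzeit [10] extended her result to $L_2$-Sobolev balls. Both treat balls defined by Euclidean norms. Related problems with nulls of the form $\|f\|_p\le\epsilon$ are studied in [14].

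**Shape.** Juditsky and Nemirovski [13] considered, for $k=0,1,2$ and $1\le r<\infty$,
$$H_0:f\in H(s,B)\cap K_k\qquad\text{against}\qquad H_1:f\in H(s,B),\quad \operatorname{dist}_{L_r}(f,K_k)\ge\rho. \tag{2}$$
They showed that the rate is $n^{-s/(2s+1)}$ up to a logarithmic factor. For the orthant in $\mathbb R^d$ with noise level $\sigma$, Blanchard, Carpentier and Gutzeit [1] placed the Euclidean separation rate between $\sigma\sqrt d(\log d)^{-3/2}$ and $\sigma\sqrt d$, for $\alpha<8/9$.

**Norms.** Lepski, Nemirovski and Spokoiny [15] estimated $\|f\|_1$ over $H(s,B)$ at the rate $(n\log n)^{-s/(2s+1)}$. Their lower bound was smaller by a power of $\log n$. Han, Jiao and Mukherjee [11] proved that $(n\log n)^{-s/(2s+1)}$ is the exact rate for non-even $L_r$ norms over $B^s_{p,\infty}$ balls with $r\le p<\infty$. They noted that the Hölder case remained open, and regarded their result as "strong moral evidence" that the upper bound of [15] is optimal.

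### 1.3 New results

**Theorem 1 (regularity).** Let $0<t<s$ and $B,B'>0$. In problem (1), $\rho_n\asymp\eta_n+\kappa_n$, where
$$\kappa_n=\begin{cases}
n^{-s/(2s+1-1/p)} & K=\Sigma_p(s,B),\ p\in\{2,4,6,\dots\},\\[2pt]
(n\log n)^{-s/(2s+1)} & K=\Sigma_p(s,B),\ 2<p<\infty,\ p\text{ not an even integer},\\[2pt]
\left(\frac{\log n}{n}\right)^{s/(2s+1)}(\log n)^{-2} & K=\Sigma_\infty(s,B)\text{ or }K=\mathrm{Lip}(s,B).
\end{cases}$$

The case $p=2$ is Carpentier's theorem. For even $p$ the null slows the rate exactly when $s<2t(1-1/p)$. In the other cases it does so exactly when $s<2t$, and then the Bull–Nickl exponent is the correct one. All the balls $\Sigma_p(s,B)$ with $p\ge2$ lie inside Carpentier's and have $L_2$ entropy of the same order. Thus shrinking the null can make testing polynomially harder, and entropy does not determine the rate.

**Theorem 2 (shape).** Let $k\ge0$ be an integer, $s>0$, $s\ge k$ and $1\le r<\infty$. In problem (2),
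$$\rho_n\asymp\Big(\frac{\log n}{n}\Big)^{s/(2s+1)}\frac1{(\log n)^2}.$$

**Theorem 3 (norms).** Let $s>0$ and $1\le r<\infty$. Let $\mathcal N(f)=\|f\|_r$ with $r$ not an even integer, or $\mathcal N(f)=\|f_-\|_r=\operatorname{dist}_{L_r}(f,K_0)$ with $r$ arbitrary. Then
$$\inf_{\hat T}\sup_{f\in H(s,B)}\big(\mathbb E_f(\hat T-\mathcal N(f))^2\big)^{1/2}\asymp\Big(\frac{\log n}{n}\Big)^{s/(2s+1)}\frac1{\log n}.$$

This improves the upper bounds of [11, 15] by the factor $(\log n)^{-1/(2s+1)}$. Theorems 2 and 3 also show that testing positivity is easier than estimating the distance to positivity, by exactly a factor $\log n$. Along the way we show that the orthant rate is $\sigma\sqrt d(\log d)^{-3/2}$ (Corollary 5).

All parameters are assumed known. We do not treat $p<2$, and for non-integer $s$ the null ball is defined by wavelets, as in [4].

### 1.4 Methods

The lower bounds use the moment-matching method of [3, 13, 15]. The distinction between even and non-even powers, and the use of unbiased estimators of polynomials, go back to [15]. The upper bounds rest on three tools.

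1. **A polynomial certificate for any convex set** (Section 3). It has degree $O(m)$ and detects distances of order $m^{-2}$. The construction adapts the Dubiner metric and the fast decreasing polynomials of Dai and Prymak [8]. In one dimension, a related statistical use of Chebyshev polynomials appears in [5].
2. **A sign-preserving spline decomposition** (Section 4). It reduces a differential inequality to convex constraints of bounded dimension, without changing the constants in the inequality.
3. **Analytic extrapolation in the resolution level** (Section 6). It estimates polynomials of degree $c\log n$ in the point value $f(x)$ with negligible bias. This removes the smoothing bias that limits the estimators of [11, 15].

We use standard facts of approximation theory [9]. These include Jackson's theorem and the bound
$$|P(z)|\le(1+2|z|)^{\deg P}\sup_{[-1,1]}|P|,\qquad z\in\mathbb C. \tag{3}$$

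## 2. Lower bounds

Two laws *match $m$ moments* if they integrate all polynomials of degree at most $m$ equally.

**Lemma 1.**

(a) For each $m\ge1$ there are laws $\mu_0$ on $[-1,1]$ and $\mu_1$ on $[-1,1]\cup\{1+m^{-2}\}$ that match $m$ moments, with $\mu_1\{1+m^{-2}\}\ge1/2$.

(b) Let $r\ge1$, and let $G(u)=|u|^r$ with $r$ not even, or $G(u)=(u_-)^r$. There are random variables $U_0,U_1$ with all moments finite and $\mathbb EG(U_0)<\mathbb EG(U_1)$, such that $\sin(U_0/m)$ and $\sin(U_1/m)$ match $m$ moments for every $m$.

(c) For even $p$ there are bounded $U_0,U_1$ that match $p-1$ moments, with $\mathbb EU_0^p<\mathbb EU_1^p$.

(d) Let $\mu_0,\mu_1$ be supported in an interval of length $A$ and match $m\ge1$ moments. Let $\delta$ be the total variation distance between the laws $(\mu_b*N(0,1))^{\otimes d}$, $b=0,1$.

- (I) If $d\le n$, $m\ge2L$ and $A^2\le m/20$, then $\delta\to0$.
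- (II) If $m$ is fixed and $A\le cd^{-1/(2m+2)}$, then $\delta$ is arbitrarily small for small $c$.

*Proof.* (a) This is essentially a lemma of [13]. By Chebyshev's extremal property, $|P(1+m^{-2})|\le\cosh(\sqrt2)\sup_{[-1,1]}|P|$ whenever $\deg P\le m$. By Hahn–Banach, evaluation at $1+m^{-2}$ is represented on these polynomials by a signed measure $\nu$ on $[-1,1]$ of total variation at most 3. Its total mass is 1, so $\nu_+$ has mass $Z\le2$. Take $\mu_0=\nu_+/Z$ and $\mu_1=(\delta_{1+m^{-2}}+\nu_-)/Z$.

(b) The function $G$ is not smooth at 0, so its distributional Fourier transform is not supported in $[-1,1]$. Hence there is a real Schwartz function $g$ with $\hat g=0$ on $[-1,1]$ and $\int Gg>0$. In particular $\int g=0$. Give $U_1$ and $U_0$ densities proportional to $g_+$ and $g_-$. A polynomial of degree at most $m$ in $\sin(u/m)$ has frequencies in $[-1,1]$, so it integrates to zero against $g$.

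(c) Normalize the positive and negative parts of $\sum_{i=0}^p(-1)^{p-i}\binom pi\delta_i$.

(d) Translate so that the common mean is 0. By Jensen's inequality, the density of $\mu_0*N(0,1)$ relative to $N(0,1)$ is at least $e^{-A^2/2}$. Expanding the difference of the two relative densities in Hermite polynomials gives, for one coordinate,
$$\chi^2\le4e^{A^2/2}\sum_{l>m}\frac{A^{2l}}{l!}\le4e^{3A^2/2}\frac{A^{2m+2}}{(m+1)!}.$$
This is at most $4e^{-m}$ in case (I), and at most $Cc^{2m+2}/d$ in case (II). The products have divergence $(1+\chi^2)^d-1$. ∎

It now suffices to construct priors that give probability tending to one to $H_0$ and $H_1$, and whose mixtures are within total variation $(1-\alpha)/2$. The noise level of an empirical coefficient $\theta_{ji}$ is of order $(2^j/n)^{1/2}$.

**The term $\eta_n$.** Take $2^j\asymp n^{2/(4t+1)}$. Compare $f=0$ with independent uniform signs $\theta_{ji}=\pm c2^{-jt}$ at this single level. Case (II) applies with $m=1$. Every null in Theorem 1 satisfies $|\theta_j|_2\le C2^{-js}$. The distance to it is therefore at least $c2^{-jt}-C2^{-js}\gtrsim\eta_n$.

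**Finite $p$.** Take $U_b$ from (c) if $p$ is even, and from (b) with $G=|\cdot|^p$ otherwise. In the first case let $\xi_i$ be independent copies of $\lambda U_b$. In the second let them be copies of $\lambda m\sin(U_b/m)$, with $m=\lceil2L\rceil$. Choose the constant $\lambda$ so that $\mathbb E|\lambda U_0|^p<1<\mathbb E|\lambda U_1|^p$.

Put $\theta_{ji}=B2^{-js}\xi_i$ at a single level $j$. Take $2^j$ within a factor 2 of $C_1n^{1/(2s+1-1/p)}$ in the first case, and of $C_1(nL)^{1/(2s+1)}$ in the second. For large $C_1$, cases (II) and (I) apply respectively. The signals lie in $\Sigma_2(t,B')$, because $L2^{-js}=o(2^{-jt})$.

Each moment of $\xi_i$ is bounded uniformly in $n$. By Chebyshev's inequality and dominated convergence, $|\xi|_p^p\to\mathbb E|\lambda U_b|^p$ in probability, and $|\xi|_{2p-2}\le C$ with probability tending to one. So the first prior concentrates on $K$.

For the second prior, let $|y|_p\le1$ and pair $\xi-y$ with the vector $(\operatorname{sign}(\xi_i)|\xi_i|^{p-1})_i$. Hölder's inequality gives
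$$|\xi-y|_2\,|\xi|_{2p-2}^{p-1}\ge|\xi|_p^{p-1}(|\xi|_p-1).$$
Thus the distance to $K$ is $\gtrsim2^{-js}\asymp\kappa_n$ with probability tending to one.

**The ball $\Sigma_\infty$.** Take $2^{-j}\asymp h$ and $\theta_{ji}=B2^{-js}\xi_i$, with $\xi_i\sim\mu_b$ from (a). Here $A^2\lesssim L$, so (I) applies with $m=\lceil C_1L\rceil$ and $C_1$ large. Under $\mu_1$, with probability tending to one, at least a quarter of the $\xi_i$ equal $1+m^{-2}$. The distance to $K$ is then $\gtrsim\psi/L^2$.

**The sets $\mathrm{Lip}(k,B)$ and $K_k$.** Choose $\varphi\in C_c^\infty(0,1)$ with $|\varphi^{(k)}|\le1$ and $\varphi^{(k)}=1$ on an interval $I_0$. To construct it, take a nonnegative plateau function of height 1 with very short support in $(0,\frac12)$. Cancel its moments of orders $0,\dots,k-1$ by a small function supported in $(\frac12,1)$, and integrate $k$ times.

With $d=\lceil1/h\rceil$ put
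$$u_\xi(x)=ad^{-s}\sum_{i=0}^{d-1}\xi_i\varphi(dx-i),$$
where the $\xi_i$ are as in the preceding case. The sufficient statistics are $d$ independent Gaussians, again with $A^2\lesssim L$, so (I) applies.

For $\mathrm{Lip}(s,B)$ take $k=s$, $a=B$ and $f=u_\xi$. This lies in $\Sigma_2(t,B')$, because $|\theta_j(f)|_2\lesssim\min(d^{-s},2^{-js})\le d^{t-s}2^{-jt}$. For $K_k$ take $f=ad^{k-s}x^k/k!-u_\xi$. Since $s\ge k$, this lies in $H(s,B)$ for small $a$.

In both cases $\mu_0$ gives signals in the null. Under $\mu_1$, with probability tending to one, the constraint on $f^{(k)}$ is violated by $ad^{k-s}m^{-2}$ on at least $d/4$ plateaus. Fix a nonzero $\chi\ge0$ in $C_c^\infty(I_0)$, and let $w$ be the sum of $\chi(dx-i)$ over those plateaus. Every $g$ satisfying the constraint has
$$d^{k-s}m^{-2}\lesssim\Big|\int(f-g)w^{(k)}\Big|\lesssim d^k\|f-g\|_1 .$$
So the distance is $\gtrsim\psi/L^2$ in every $L_r$.

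**Theorem 3.** Take $f=u_\xi$ with $\varphi\ge0$, small $a$, $m=\lceil C_1L\rceil$, and $\xi_i$ distributed as $\sin(U_b/m)$ from (b). Case (I) applies. Moreover
$$\mathcal N(f)^r=(ad^{-s}/m)^r\,\|\varphi\|_r^r\;d^{-1}\sum_iG(m\xi_i),$$
and the average converges in probability to $\mathbb EG(U_b)$. Under two asymptotically indistinguishable priors, $\mathcal N(f)$ thus concentrates at two values whose difference is of order $\psi/L$. This proves the lower bound.

## 3. Testing many convex constraints

**Lemma 2.** Let $Z$ be a centred Gaussian vector in $\mathbb R^D$ or $\mathbb C^D$, with known law and $\mathbb E|Z|^2\le\sigma^2$. Let $\Phi$ be a polynomial with $|\Phi(z)|\le(2+|z|)^\mu$ on $\mathbb C^D$, where $\mu\ge1$. From $\theta+Z$ one can form an unbiased estimator $\hat\Phi$ of $\Phi(\theta)$ with
$$(\mathbb E|\hat\Phi|^2)^{1/2}\le(2+|\theta|+C\sigma\sqrt\mu)^\mu .$$

*Proof.* As in [15], let $Z'$ be an independent copy of $Z$ and put $\hat\Phi=\mathbb E[\Phi(\theta+Z+iZ')\mid Z]$. The law of $(Z,Z')$ is invariant under rotations of the pair. Hence the law of $Z+iZ'$ is invariant under multiplication by $e^{i\phi}$. Averaging over $\phi$ gives $\mathbb E\hat\Phi=\Phi(\theta)$. The bound follows from Jensen's and Minkowski's inequalities and $(\mathbb E|Z|^{2\mu})^{1/(2\mu)}\le C\sigma\sqrt\mu$. ∎

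**Lemma 3.** For $D\ge1$ and $r\ge1$ there is $A=A(D,r)\ge1$ with the following property. For every nonempty compact convex subset $\Gamma$ of the unit ball of $\mathbb R^D$ and every integer $m\ge1$, there is a real polynomial $\Phi$ such that
$$\Phi\le A\ \text{ on }\Gamma,\qquad \Phi\ge\big(m^2\operatorname{dist}(\cdot,\Gamma)\big)^r\ \text{ on }\mathbb R^D,\qquad|\Phi(z)|\le(2+|z|)^{Am}\ \text{ on }\mathbb C^D.$$

*Proof.* Fix $\lambda\in\{1,\dots,3m^2\}$ and let
$$\Omega=\{m^2\operatorname{dist}(\cdot,\Gamma)\le\lambda\},\qquad S_\lambda=\{\lambda-1\le m^2\operatorname{dist}(\cdot,\Gamma)\le\lambda\}.$$
Let $h_\Gamma$ be the support function of $\Gamma$. For unit vectors $u$ and $x,y\in\Omega$ define
$$\gamma_u(x)=\big(\lambda+m^2(h_\Gamma(u)-u\cdot x)\big)^{1/2}\in[0,3m],\qquad\delta(x,y)=\max_u|\gamma_u(x)-\gamma_u(y)|.$$
Then $\delta$ is a metric on the convex body $\Omega$.

*Step 1: packing.* For $a,b\ge0$ and $0<\tau\le1$,
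$$\big|\sqrt{(1-\tau)a+\tau b}-\sqrt a\big|\le\sqrt\tau\,|\sqrt b-\sqrt a|.$$
So the homothety with centre $x$ and ratio $\tau$ maps the $\delta$-ball $B(x,R)$ into $B(x,\sqrt\tau R)$. It follows that $\operatorname{vol}B(x,R)\le(R/\rho)^{2D}\operatorname{vol}B(x,\rho)$ for $\rho\le R$. Comparing volumes of disjoint balls,
$$\text{a }\rho\text{-separated subset of a ball of radius }R\text{ has at most }(1+4R/\rho)^{2D}\text{ points.}\tag{4}$$

*Step 2: ridge polynomials.* Given $y\in\Omega$, a unit vector $u$ and $R\in[\frac12,3m]$, there is a polynomial $q$ of degree at most $Cm/R$ such that, on $\Omega$,
$$0\le q\le1,\qquad q(x)\ge1-C\delta(x,y)^2/R^2,\qquad q(x)\le\tfrac12\ \text{ if }|\gamma_u(x)-\gamma_u(y)|\ge R.$$

To see this, write $\gamma_u(x)=6m\sin(\phi/2)$ with $\phi\in[0,\pi/3]$, and let $\phi_0$ correspond to $y$. Then $\cos\phi=1-\gamma_u(x)^2/(18m^2)$ is affine in $x$, and
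$$2m|\phi-\phi_0|\le|\gamma_u(x)-\gamma_u(y)|\le3m|\phi-\phi_0|.$$
Let $N=\lceil6\pi m/R\rceil$, and let $F(\phi)=\sin^2(N\phi/2)/(N\sin(\phi/2))^2$ be the normalized Fejér kernel. It takes values in $[0,1]$ and satisfies $1-N^2\phi^2/2\le F(\phi)\le\pi^2/(N\phi)^2$ for $|\phi|\le\pi$. Put
$$q=1-\big(1-F(\phi-\phi_0)\big)\big(1-F(\phi+\phi_0)\big).$$
This is even in $\phi$, hence a polynomial in $\cos\phi$, and its degree is below $2N$. The three properties follow from
$$F(\phi-\phi_0)\le q\le F(\phi-\phi_0)+F(\phi+\phi_0),\qquad|\phi-\phi_0|\le\phi+\phi_0\le\pi .$$

*Step 3: localized polynomials.* Fix $y\in\Omega$. For each integer $\nu\ge0$ with $2^\nu\le3m$, take a maximal $2^{\nu-1}$-separated subset of the annulus $\{2^\nu\le\delta(\cdot,y)<2^{\nu+1}\}$. By (4) it has at most $17^{2D}$ points. For each such point $z$, choose $u$ attaining $\delta(z,y)$ and take the polynomial of Step 2 with $R=2^{\nu-1}$. It is at most $\frac12$ within distance $2^{\nu-1}$ of $z$. Hence the product $q_\nu$ of these polynomials is at most $\frac12$ on the annulus.

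Fix an integer $\beta\ge2D+2r+4$ and put $P_y=\prod_\nu q_\nu^{2\beta(\nu+1)}$. This is nonnegative on $\mathbb R^D$, and its degree is at most $Cm\sum_\nu(\nu+1)2^{-\nu}\le Cm$. On $\Omega$,
$$1-C\delta(x,y)^2\le P_y(x)\le C(1+\delta(x,y))^{-\beta}.$$
The left inequality uses $\sum_\nu(\nu+1)4^{-\nu}<\infty$. In particular $P_y(x)\ge\frac12$ when $\delta(x,y)\le c_0$, for a constant $c_0>0$.

*Step 4: summation.* Let $\Phi_\lambda=2\sum_yP_y$, summed over a maximal $c_0$-separated subset of $S_\lambda$. Then $\Phi_\lambda\ge1$ on $S_\lambda$.

For $x\in\Gamma$ and $y\in S_\lambda$ we have $1+\delta(x,y)\ge\sqrt\lambda$. This is trivial for $\lambda=1$. Otherwise let $u$ point towards $y$ from its projection on $\Gamma$; then $\gamma_u(y)\le1$ and $\gamma_u(x)\ge\sqrt\lambda$. Summing over dyadic annuli with (4) gives $\Phi_\lambda\le C\lambda^{-(\beta-2D)/2}\le C\lambda^{-r-2}$ on $\Gamma$. Define
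$$\Phi(x)=\sum_{\lambda=1}^{3m^2}\lambda^r\Phi_\lambda(x)+C\Big(\sum_ix_i^2\Big)^{m+\lceil r\rceil}.$$
This is bounded by a constant on $\Gamma$. The first term gives the required lower bound where $\operatorname{dist}(x,\Gamma)\le3$. Elsewhere $|x|>2$ and $\operatorname{dist}(x,\Gamma)\le2|x|$, so the second term gives it.

Finally, each ridge factor is a univariate polynomial bounded by 1 on $[-1,1]$, composed with an affine function of modulus at most $2+|z|$. There are at most $Cm^{2D+2}$ terms $P_y$ in total. So (3) gives the bound on $\mathbb C^D$. ∎

Now let $X_i\sim N(\theta_i,V_i)$ in $\mathbb R^D$, for $i=1,\dots,N$, with $V_i$ known and $\operatorname{tr}V_i\le\sigma^2$. Suppose that each $X_i$ is independent of $X_{i'}$ for all but a bounded number of indices $i'$. For nonempty closed convex sets $\Gamma_i$ put
$$\Delta=\Big(N^{-1}\sum_i\operatorname{dist}(\theta_i,\Gamma_i)^r\Big)^{1/r}.$$

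**Proposition 4.** Let centres $c_i$ and a radius $M>0$ be given. Put $\Lambda=\log N$ and $\omega=\log(2+\sigma\sqrt\Lambda/M)$, and suppose $\omega\le c\Lambda$. There is a test which, with error probabilities $O(N^{-1/2})$,

- accepts if $\theta_i\in\Gamma_i$ and $|\theta_i-c_i|\le M$ for all $i$;
- rejects if $\Delta\ge CM\omega^2/\Lambda^2$.

The second assertion assumes nothing about $|\theta_i-c_i|$.

*Proof.* Replace $\Gamma_i$ by its intersection with the ball of centre $c_i$ and radius $M$. This only increases $\Delta$. If an intersection is empty, always reject.

Choose $\tau=C\sigma\sqrt\Lambda$ so that $\max_i|X_i-\theta_i|\le\tau$ with probability at least $1-1/N$. Let $\Phi_i$ be given by Lemma 3 for $(\Gamma_i-c_i)/M$. Let $\hat\Phi_i$ be the estimator of $\Phi_i((\theta_i-c_i)/M)$ from Lemma 2. Reject if
$$\max_i\operatorname{dist}(X_i,\Gamma_i)>\tau\qquad\text{or}\qquad N^{-1}\sum_i\hat\Phi_i>A+1.$$

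Except with probability $1/N$, the first rule does not reject under the null, and does reject when some $\operatorname{dist}(\theta_i,\Gamma_i)>2\tau$. So we may assume that $|\theta_i-c_i|\le M+2\tau$ for all $i$. For $m\le\Lambda$, Lemma 2 then gives
$$\mathbb E\hat\Phi_i^2\le(3+C\sigma\sqrt\Lambda/M)^{2Am}\le e^{C_1m\omega},\qquad C_1\ge1.$$
Take $m=\lfloor\Lambda/(2C_1\omega)\rfloor\ge1$. The average of the $\hat\Phi_i$ has variance $O(N^{-1/2})$. Its mean is at most $A$ under the null and is always at least $(m^2\Delta)^r$. Chebyshev's inequality completes the proof. ∎

Adding and subtracting independent Gaussian noise splits the data into two independent copies with doubled variance. The centres may therefore be computed from the first copy. Rounding them to a lattice of mesh $M$, and enlarging $M$ by a constant factor, makes the resulting test measurable. Taking the first copy of $X_i$ as $c_i$, with $M=C\sigma\sqrt\Lambda$, gives the following.

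**Corollary 5.** The hypothesis "$\theta_i\in\Gamma_i$ for all $i$" can be tested against $\Delta\ge C\sigma(\log N)^{-3/2}$ with error probabilities $O(N^{-1/2})$. In particular, the lower bound $\sigma\sqrt d(\log d)^{-3/2}$ of [1] for the orthant in $\mathbb R^d$ is sharp.

## 4. Differential inequalities as local convex constraints

In this section $k\ge1$, and $K$ is $\mathrm{Lip}(k,B)$ or $K_k$, viewed as a subset of $L_r$.

Let $b$ be the cardinal B-spline of degree $k$, supported on $[0,k+1]$. The functions $b_{ji}(x)=b(2^jx-i)$, $i\in\mathbb Z$, are nonnegative and sum to one. Their supports are $I_{ji}=2^{-j}[i,i+k+1]$. For each of the $N_j=(2^j-k)_+$ indices with $I_{ji}\subset[0,1]$, define
$$\zeta_{ji}(x)=(-1)^k2^j\Big(\tfrac{d^k}{dy^k}\big[y^lb(y)\big]\Big|_{y=2^jx-i}\Big)_{0\le l<k},\qquad\vartheta_{ji}(f)=\int f\zeta_{ji}\in\mathbb R^k .$$
Note that $|\zeta_{ji}|\le C2^j$ and $\int\zeta_{ji}=0$. Let $\Gamma_{ji}$ be the closure of $\vartheta_{ji}(K)$. It is convex and contains 0. Put
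$$\Delta_j(f)=\Big(N_j^{-1}\sum_i\operatorname{dist}(\vartheta_{ji}(f),\Gamma_{ji})^r\Big)^{1/r},$$
with $\Delta_j=0$ if $N_j=0$. All the $\Delta_j$ vanish on $K$.

**Proposition 6.** For $1\le r<\infty$ and $f\in L_r$,
$$\operatorname{dist}_{L_r}(f,K)\le C\sum_j\Delta_j(f).\tag{5}$$

Write $v\preceq w$ if $v(x)$ lies between $0$ and $w(x)$ at every point.

**Lemma 7.** Let $I$ be a compact interval and $w\in C^{k-1}(I)$, with $w^{(k-1)}$ absolutely continuous. Then $w=P+R$, where $P$ is a polynomial of degree less than $k$, $P\preceq w$, $R\preceq w$, and
$$\sup_I|R^{(l)}|\le|I|^{k-1-l}\int_I|w^{(k)}|,\qquad0\le l<k.\tag{6}$$

*Proof.* Start with $P=0$ and $R=w$. Count the zeros of $R$ with multiplicity, capping each multiplicity at $k$. Suppose there are fewer than $k$, and let $Z$ be the monic polynomial with exactly those zeros. By Taylor's formula, $R/Z$ extends to a continuous function without zeros on $I$. Let $c$ be its value of least modulus.

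Then $cZ\preceq R$. The function $R-cZ=Z(R/Z-c)$ keeps the old zeros and gains a zero, or a unit of multiplicity, at a point where $R/Z=c$. Replace $(P,R)$ by $(P+cZ,R-cZ)$.

After at most $k$ steps, $R$ has at least $k$ zeros. By Rolle's theorem each $R^{(l)}$ with $l<k$ vanishes somewhere on $I$. Since $R^{(k)}=w^{(k)}$, integration gives (6). ∎

*Proof of Proposition 6.*

*Step 1: duality.* Let $r'$ be the exponent conjugate to $r$. Since $K$ is convex,
$$\operatorname{dist}_{L_r}(f,K)=\sup_{\|v\|_{r'}\le1}\Big(\int fv-\sup_{g\in K}\int gv\Big).$$
The set $K$ contains all polynomials of degree less than $k$, so only $v$ orthogonal to them matter. Such a $v$, extended by zero, equals $(-1)^kw^{(k)}$ for some $w\in C^{k-1}(\mathbb R)$ supported in $[0,1]$.

For $\mathrm{Lip}(k,B)$ put $S(w)=B\int|w|$. For $K_k$ put $S(w)=0$ if $w\le0$, and $S(w)=\infty$ otherwise. Taking $g^{(k)}=B\operatorname{sign}w$ in the first case, and large multiples of $1_{\{w>0\}}$ in the second, shows that $\sup_K\int gv\ge S(w)$. It therefore suffices to bound $\int fv-S(w)$ when $S(w)<\infty$.

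*Step 2: decomposition.* We construct, by induction on $J$, a representation
$$w=\sum_{j=1}^J\sum_ib_{ji}P_{ji}+w_J,\qquad w_J=\sum_ib_{Ji}R_{Ji}.\tag{7}$$
On $I_{ji}$ we require that $P_{ji}$ and $w-R_{ji}$ are polynomials of degree less than $k$, that $P_{ji}\preceq w$ and $R_{ji}\preceq w$, and that $R_{ji}$ satisfies (6).

For $J=0$ take $R_{0i}=w$. It satisfies (6), because $I_{0i}$ has length at least 2 and so $w$ vanishes on a subinterval of it.

For the inductive step use the refinement equation
$$b_{Ji}=\sum_{i'}c_{i'-2i}\,b_{J+1,i'},\qquad c_l=2^{-k}\binom{k+1}l .$$
Here $\sum_ic_{i'-2i}=1$, and $I_{J+1,i'}\subset I_{Ji}$ whenever $c_{i'-2i}>0$. Thus $w_J=\sum_{i'}b_{J+1,i'}\tilde R_{i'}$, where $\tilde R_{i'}=\sum_ic_{i'-2i}R_{Ji}$ is a convex combination. In particular $\tilde R_{i'}\preceq w$, and $w-\tilde R_{i'}$ is a polynomial of degree less than $k$. Lemma 7 on $I_{J+1,i'}$ splits $\tilde R_{i'}=P_{J+1,i'}+R_{J+1,i'}$, which completes the induction.

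Let $I^*_{ji}$ be the concentric triple of $I_{ji}$. Since $P_{ji}\preceq\tilde R_i$, the bound (6) at level $j-1$ gives
$$\sup_{I_{ji}}|P_{ji}|\le C2^{-j(k-1)}\int_{I_{ji}^*}|v|.\tag{8}$$
If $I_{ji}\not\subset[0,1]$, then $P_{ji}\preceq w$ vanishes on an interval, so $P_{ji}=0$. Put $a_{ji}=b_{ji}P_{ji}$. Every summand in (7) has the sign of $w$, and therefore
$$\sum_{j,i}S(a_{ji})\le S(w).\tag{9}$$

*Step 3: the remainder.* By (6), $\|w_J\|_\infty\to0$. By (6) and Leibniz's rule,
$$|w_J^{(k)}|\le|v|+C\sum_i1_{I_{Ji}}\,2^J\int_{I_{Ji}}|v|,$$
so $\|w_J^{(k)}\|_{r'}\le C$. Hence $\int fw_J^{(k)}\to0$. This holds for smooth $f$ by integration by parts, and for all $f\in L_r$ by density.

*Step 4: conclusion.* Let $p_{ji}\in\mathbb R^k$ be the coefficient vector of $P_{ji}$ in the variable $2^jx-i$. Then $(-1)^ka_{ji}^{(k)}=2^{j(k-1)}p_{ji}\cdot\zeta_{ji}$.

For $g\in K$ we have $(-1)^k\int ga_{ji}^{(k)}\le S(a_{ji})$. Indeed, this inequality holds for functions in $C_c^\infty(0,1)$ by the definition of $K$, and it extends to $a_{ji}$ by slightly contracting the support and mollifying. Using (8),
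$$(-1)^k\int fa_{ji}^{(k)}-S(a_{ji})\le2^{j(k-1)}|p_{ji}|\operatorname{dist}(\vartheta_{ji}(f),\Gamma_{ji})\le C\operatorname{dist}(\vartheta_{ji}(f),\Gamma_{ji})\int_{I^*_{ji}}|v|.$$
The intervals $I^*_{ji}$ have bounded overlap, so by Hölder's inequality the sum over $i$ is at most $C\Delta_j(f)$. Sum over $j\le J$, use (7) and (9), and let $J\to\infty$. ∎

For $K=\Sigma_\infty(s,B)$ and $r=2$ we use the same notation, with $\vartheta_{ji}=\theta_{ji}$ and $\Gamma_{ji}=[-B2^{-js},B2^{-js}]$. Then (5) follows from Parseval's identity.

For both $\Sigma_\infty(s,B)$ and $\mathrm{Lip}(s,B)$,
$$|\vartheta_{ji}(f)|\le C2^{-js}\quad\text{for }f\in K,\qquad|\vartheta_j(f)|_2\le C2^{-jt}\quad\text{for }f\in\Sigma_2(t,B').\tag{10}$$
For $\Sigma_\infty$ this holds by definition. For $\mathrm{Lip}$, the first bound follows by integrating by parts $k=s$ times. Integration by parts and the Cauchy–Schwarz inequality also give $|\vartheta_j(g)|_2\le C\min(\|g\|_2,2^{-jk}\|g^{(k)}\|_2)$. For $g=Q_lf$ the right side is at most $C2^{-lt}\min(1,2^{(l-j)k})$. Summing over $l$ gives the second bound, since $0<t<k$.

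## 5. Upper bounds in Theorem 1, and in Theorem 2 for $k\ge1$

### 5.1 Preliminaries

**A pilot estimator.** Split the data into two independent copies and choose $j_0$ with $2^{-j_0}\asymp h$. Let $\hat f$ be the empirical wavelet expansion of the first copy up to level $j_0$. Write
$$u=f-\hat f=\sum_{l\ge0}u_l,\qquad u_0=\sum_{j\le j_0}Q_jf-\hat f,\qquad u_l=Q_{j_0+l}f\quad(l\ge1).$$
Let $\mathcal E$ be the event that all these empirical coefficients are within $C\sqrt{L/n}$ of $\langle f,e_{ji}\rangle$. It has probability at least $1-1/n$. For $f\in H(s,B)$, on $\mathcal E$,
$$\|u_l\|_\infty\le C\psi2^{-ls},\qquad\|u_l'\|_\infty\le C2^{j_0+l}\psi2^{-ls}\qquad(l\ge0).\tag{11}$$

**Taking roots.** For $x\ge0$ and $r\ge1$ we have $|T_+^{1/r}-x|\le\min(|T-x^r|^{1/r},|T-x^r|/x^{r-1})$. Treating $x\le\varepsilon$ and $x>\varepsilon$ separately gives, for a random variable $T$,
$$\|T-x^r\|_{L^2(\mathbb P)}\lesssim\varepsilon(\varepsilon+x)^{r-1}\quad\Longrightarrow\quad\|T_+^{1/r}-x\|_{L^2(\mathbb P)}\lesssim\varepsilon.\tag{12}$$

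### 5.2 The nulls $\Sigma_\infty$, $\mathrm{Lip}$ and $K_k$ with $k\ge1$

Let $X_{ji}$ be the empirical version of $\vartheta_{ji}(f)$ in the second copy. At each level these vectors satisfy the assumptions of Proposition 4, with $N_j\asymp2^j$ and $\sigma_j^2=C2^j/n$. Note that $\sigma_j\sqrt L\asymp\psi2^{(j-j_0)/2}$.

For $j=j_0+\ell$ with $\ell\ge1$, put $M_j=C\psi2^{-\gamma\ell}$, where $\gamma=\min(s,1)/2$. We choose centres as follows.

- For $\Sigma_\infty$ and $\mathrm{Lip}$, take $c_{ji}=0$. By (10), $|\vartheta_{ji}(f)-c_{ji}|\le M_j$ under the null.
- For $K_k$, take $c_{ji}=\vartheta_{ji}(\hat f)$. By (11) and $\int\zeta_{ji}=0$, on $\mathcal E$ and under both hypotheses,
$$|\vartheta_{ji}(f)-c_{ji}|\lesssim\sum_l\psi2^{-ls}\min(1,2^{l-\ell})\lesssim\psi2^{-\gamma\ell}.$$
So this difference is at most $M_j$ if the constant in $M_j$ is large.

Put $J=j_0+\lceil\sqrt L\rceil$. We run the following tests and reject if any of them rejects.

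**Levels $j\le j_0/2$.** Reject if some $\operatorname{dist}(X_{ji},\Gamma_{ji})$ exceeds $C\sigma_j\sqrt L$. With total error $o(1)$, this detects $\Delta_j\ge\varepsilon_j:=C\psi2^{(j-j_0)/2}$.

**Levels $j_0/2<j\le j_0$.** Use Corollary 5. It detects $\Delta_j\ge\varepsilon_j:=C\psi L^{-2}2^{(j-j_0)/2}$.

**Levels $j_0<j=j_0+\ell\le J$.** Use Proposition 4 with $c_{ji}$ and $M_j$. Here $\omega\lesssim\ell\lesssim\sqrt L$ and $\Lambda\asymp L$. It detects $\Delta_j\ge\varepsilon_j:=C\psi L^{-2}\ell^22^{-\gamma\ell}$.

The error probabilities so far sum to $o(1)$, and $\sum_{j\le J}\varepsilon_j\lesssim\psi/L^2$.

**Levels $j>J$, for $K_k$.** Reject if some $\operatorname{dist}(c_{ji},\Gamma_{ji})>M_j$. On $\mathcal E$ this never happens under the null. On $\mathcal E$, acceptance implies
$$\sum_{j>J}\Delta_j\le2\sum_{j>J}M_j\lesssim\psi2^{-\gamma\sqrt L}=o(\psi/L^2).$$

**Levels $j>J$, for $\Sigma_\infty$ and $\mathrm{Lip}$.** As in [4], we use quadratic statistics. The variable $N_j^{-1}\sum_i(|X_{ji}|^2-\operatorname{tr}\operatorname{Cov}X_{ji})$ has mean $|\vartheta_j|_2^2$ and variance $\lesssim(\sigma_j^4+\sigma_j^2|\vartheta_j|_2^2)/N_j$. By (12), the square root $T_j$ of its positive part satisfies
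$$\mathbb E\big|T_j-|\vartheta_j|_2\big|\lesssim2^{j/4}n^{-1/2}.$$
Choose $j_*$ with $2^{j_*}\asymp n^{2/(4t+1)}$. By Markov's inequality, $\sum_{J<j\le j_*}|T_j-|\vartheta_j|_2|\le C\eta_n$ with probability at least $1-\alpha/8$.

Reject if $\sum_{J<j\le j_*}T_j>C(\eta_n+2^{-Js})$. On the event just described, (10) shows that the null is accepted. On the same event, acceptance of $f\in\Sigma_2(t,B')$ implies
$$\sum_{j>J}\Delta_j\le\sum_{j>J}|\vartheta_j|_2\lesssim\eta_n+2^{-Js}+2^{-j_*t}\lesssim\eta_n+2^{-Js}.\tag{13}$$
Here $2^{-Js}=o(\psi/L^2)$.

Finally, suppose that $\operatorname{dist}(f,K)$ exceeds a large multiple of the claimed rate. By (5), either $\Delta_j\ge\varepsilon_j$ for some $j\le J$, or $\sum_{j>J}\Delta_j$ exceeds the bound implied by acceptance. The corresponding test rejects, except with the stated error probability. This proves the upper bounds for these nulls.

### 5.3 The nulls $\Sigma_p$ with $p<\infty$

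We use [7, Theorem 3], with sparsity equal to the dimension. In our normalization it states the following. From $N(\theta,\sigma^2I_d)$ with $d\ge4$, the quantity $|\theta|_p$ can be estimated, uniformly over $\theta\in\mathbb R^d$, with root mean square error at most $C\sigma(\log d)^{-1/2}$ for every $1<p<\infty$, and at most $C\sigma d^{-1/(2p)}$ for even $p$.

Now choose $J$ with $2^{-Js}\asymp\kappa_n$, and let $T_j'$ be this estimator at level $j$. In both cases $\sum_{j\le J}\mathbb E|T_j'-|\theta_j|_p|\lesssim\kappa_n$. By Markov's inequality, the sum of these errors is at most $C\kappa_n$ with probability at least $1-\alpha/8$.

Reject if $\sum_{j\le J}(T_j'-B2^{-js})_+>C\kappa_n$, or if the quadratic test of Section 5.2 rejects when run with this $J$ and $\vartheta=\theta$. That test is valid because $|\theta_j|_2\le|\theta_j|_p\le B2^{-js}$ under the null.

Shrink each level $j\le J$ radially into its ball and delete the other levels. Since $|\cdot|_2\le|\cdot|_p$, this gives
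$$\operatorname{dist}_{L_2}(f,K)\le\sum_{j\le J}\big(|\theta_j|_p-B2^{-js}\big)_++\sum_{j>J}|\theta_j|_2 .$$
Outside an event of probability $\alpha/4$, the null is accepted. Outside such an event, acceptance of $f\in\Sigma_2(t,B')$ implies by (13) that the right side is $\lesssim\kappa_n+\eta_n$. Theorem 1 is proved. ∎

## 6. Extrapolation in the resolution level

Positivity and $L_r$ norms depend on the point values of $f$. Replacing $f$ by its projection at level $j_0$ would cost a bias of order $\psi$. The next proposition avoids this cost.

Let $f\in H(s,B)$ and keep the pilot of Section 5.1. Put $R_0=2^{s/2}$. By (11), we can fix $M=C\psi$ such that, on $\mathcal E$,
$$\sum_{l\ge0}R_0^l\|u_l\|_\infty\le M.$$
In particular $\|f-\hat f\|_\infty\le M$. In this section, probabilities and expectations are conditional on a first copy belonging to $\mathcal E$, unless stated otherwise.

**Proposition 8.** Fix $A\ge1$ and let $1\le m\le L$. Let $(p_x)_{x\in[0,1]}$ be a measurable family of real polynomials, possibly depending on $\hat f$, with $|p_x(z)|\le(2+|z|)^{Am}$ on $\mathbb C$. There are statistics $T(x)$ such that
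$$\big|\mathbb ET(x)-p_x(u(x)/M)\big|\le e^{-m},\qquad\mathbb ET(x)^2\le e^{Cm},$$
and $T(x)$ and $T(x')$ are independent when $|x-x'|>Ch$.

*Proof.* Fix $x$ and introduce the generating function of the resolution levels,
$$U(w)=M^{-1}\sum_{l\ge0}u_l(x)w^l .$$
It satisfies $U(1)=u(x)/M$, and $|U(w)|\le1$ for $|w|\le R_0$. Write $p_x(U(w))=\sum_la_lw^l$. Cauchy's estimate gives $|a_l|\le3^{Am}R_0^{-l}$. So for $q=\lceil C_1m\rceil$, with $C_1$ depending only on $A$ and $s$,
$$\Big|p_x(u(x)/M)-\sum_{l\le q}a_l\Big|\le e^{-m}.$$
The coefficients $a_0,\dots,a_q$ are unchanged if $U$ is replaced by its partial sum $U_q$ of degree $q$. We recover them from the circle of radius $\frac12$:
$$\sum_{l\le q}a_l=\frac1{2\pi}\int_0^{2\pi}p_x(U_q(w))\sum_{l=0}^qw^{-l}\,d\phi,\qquad w=\tfrac12e^{i\phi}.\tag{14}$$

The wavelet expansion of the second copy gives an observation of each $u_l(x)/M$. Its error $Z_l$ is centred Gaussian, with variance $\lesssim2^{j_0+l}/(nM^2)\lesssim2^l/L$. Thus we observe $U_q(w)$ with the Gaussian error $Z(w)=\sum_{l\le q}Z_lw^l$, whose law is known. For $|w|=\frac12$,
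$$(\mathbb E|Z(w)|^2)^{1/2}\lesssim L^{-1/2}\sum_l2^{-l/2}\lesssim L^{-1/2}.$$
Since $|U_q(w)|\le1$, Lemma 2 gives an unbiased estimator of $p_x(U_q(w))$ with $L^2$ norm at most $(3+C\sqrt{Am/L})^{Am}\le e^{Cm}$.

Insert this estimator in (14), and let $T(x)$ be the real part of the result. Its mean is $\sum_{l\le q}a_l$. The kernel in (14) is bounded by $2^{q+1}\le e^{Cm}$, which gives the second moment bound. Finally, $T(x)$ depends on the noise only within distance $Ch$ of $x$. ∎

### 6.1 Upper bound in Theorem 2 for $k=0$

Reject at once if $\hat f(x)<-M$ for some $x$. On $\mathcal E$ this does not happen under the null.

Otherwise let $\beta_x$ be $\max(-1,-\hat f(x)/M)$ rounded down to a multiple of $m^{-2}$. Let $p_x$ be the polynomial of Lemma 3 for $\Gamma_x=[\beta_x,1]$. Only finitely many polynomials occur, so the family is measurable. Under the null, $u(x)/M\in\Gamma_x$. In general,
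$$f_-(x)/M\le\operatorname{dist}(u(x)/M,\Gamma_x)+m^{-2}.$$

Take $m=\lfloor cL\rfloor$ with $c$ small. By Proposition 8, $\int T$ estimates $I=\int p_x(u(x)/M)\,dx$ with bias at most $e^{-m}$ and variance at most $Che^{Cm}=o(1)$. Reject if $\int T>A+1$, where $A$ is the constant of Lemma 3.

Under the null, $I\le A$. If $\|f_-\|_r\ge CM/m^2$ with $C$ large, then $I\ge A+2$. Since $M/m^2\asymp\psi/L^2$, this completes the proof of Theorem 2. ∎

### 6.2 Upper bound in Theorem 3

Let $g(y)=|y|$ or $g(y)=y_-$, and put $G=g^r$. Write $\mathcal N=\mathcal N(f)=\|g(f)\|_r$. Take $m=\lfloor cL\rfloor$ and $\varepsilon=M/m\asymp\psi/L$. For $y=\hat f(x)$ define
$$v(x)=M(M+g(y))^{r-1},\qquad G_x(z)=\frac{G(y+Mz)-G(y)}{v(x)}\quad(|z|\le1).$$
The function $G_x$ is $r$-Lipschitz and vanishes at 0. Let $p_x$ be its best uniform approximation of degree $m$ on $[-1,1]$. It depends continuously on $y$ and is bounded by $2r$ on $[-1,1]$. By (3), Proposition 8 applies to it. We estimate $\mathcal N^r=\int G(f)$ by
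$$\hat G=\int_0^1\big[G(\hat f(x))+v(x)T(x)\big]dx .$$

*Bias.* Suppose first that $g(y)\le2M$. Then $v(x)\asymp M^r$. The function $G$ has a finite Hölder seminorm of order $r$ on $\mathbb R$, so that of $G_x$ is bounded by a constant. Jackson's theorem gives $\|G_x-p_x\|_\infty\lesssim m^{-r}$. The bias at $x$ is therefore $\lesssim M^r(m^{-r}+e^{-m})\lesssim\varepsilon^r$.

Suppose instead that $g(y)>2M$. Then $g(f(x))\ge g(y)-M\ge(M+g(y))/3$. Jackson's theorem for Lipschitz functions bounds the bias at $x$ by $Cv(x)/m\lesssim\varepsilon\,g(f(x))^{r-1}$.

Integrating and using Hölder's inequality,
$$|\mathbb E\hat G-\mathcal N^r|\lesssim\varepsilon(\varepsilon+\mathcal N)^{r-1}.$$

*Variance.* We have $\|v\|_{r'}\le M(2M+\mathcal N)^{r-1}\lesssim m^r\varepsilon(\varepsilon+\mathcal N)^{r-1}$. By Proposition 8 and Hölder's inequality,
$$\operatorname{Var}\hat G\le e^{Cm}\iint_{|x-x'|\le Ch}v(x)v(x')\,dx\,dx'\lesssim e^{Cm}h^{1/r}\|v\|_{r'}^2 .$$
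For small $c$, $e^{Cm}h^{1/r}m^{2r}\to0$. So the standard deviation is also $\lesssim\varepsilon(\varepsilon+\mathcal N)^{r-1}$.

By (12), the estimator $\min(B,\hat G_+^{1/r})$ has conditional root mean square error $\lesssim\varepsilon$. The complement of $\mathcal E$ adds at most $B^2/n=o(\varepsilon^2)$ to the unconditional mean square error. Theorem 3 is proved. ∎
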